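\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,fullpage}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{question}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\sP}{\mathscr P}
\newcommand{\sQ}{\mathscr Q}
\newcommand{\sC}{\mathscr C}
\newcommand{\sX}{\mathscr X}
\newcommand{\sY}{\mathscr Y}
\newcommand{\sW}{\mathscr W}
\newcommand{\sV}{\mathscr V}
\newcommand{\sO}{\mathscr O}
\newcommand{\sL}{\mathscr L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cN}{\mathcal N}
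\newcommand{\be}{\mathbf e}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Trop}{Trop}
\DeclareMathOperator{\Star}{star}
\DeclareMathOperator{\init}{in}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\Pic}{Pic}

\title{Superabundant curves in tropical linear spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a tropical curve in the tropicalization of a linear space is a limit of rescaled tropicalizations of generic algebraic curves in that linear space if and only if it satisfies an inequality at each vertex. The genus and the dimension are arbitrary, and the inequality is automatic outside codimension two. When the residue field is $\overline{\FF}_p$, a curve that avoids codimension two and crosses walls simply can be lifted up to a multiple with no error, on any bounded region, and globally if its ends are standard.
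\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be the field of Puiseux series over $\CC$, and let $X\subset \PP^r_K$ be a linear subspace of dimension $n\geq 2$ that meets the dense torus $T$. The variety $U=X\cap T$ is the complement of a hyperplane arrangement. Its tropicalization is a tropical linear space in $N_\RR=\RR^{r+1}/\RR(1,\ldots,1)$. Every irreducible curve in $U$ gives rise to a \textit{tropical curve} in $\Trop(U)$, by which we mean a connected, balanced, rational polyhedral complex of dimension $1$, with rational vertices and positive integer weights $\omega(e)$. The relative realizability problem asks for a converse.

\begin{question}
Which tropical curves $\sP$ in $\Trop(U)$ come from algebraic curves in $U$?
\end{question}

\noindent
There are two kinds of obstruction. The first is global, and is present already for $X=\PP^r$. In that case plane curves and trees lift \cite{Mi,NS}, as do many curves whose deformation spaces have the expected dimension \cite{CFPU}. Superabundant curves are subject to further conditions involving their cycles and edge lengths \cite{Ka,Sp}, which are completely understood in genus $1$ \cite{RSW}. Ranganathan \cite{Ra} showed that every tropical curve is realized by a map to an Artin fan, so that the whole difficulty lies in passing from the Artin fan to the variety.

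The second kind of obstruction is local, and appears when $X\neq \PP^r$. Bogart--Katz \cite{BK} and Brugall\'e--Shaw \cite{BS} found fans in a tropical plane that do not come from curves in the corresponding plane. One cause is a negative local intersection number. For planes with constant coefficients there are algorithms that decide realizability, and explicit criteria in special cases \cite{BGS,BG}. We know of no earlier criterion that applies to superabundant curves of arbitrary genus in linear spaces of arbitrary dimension.

We show that the global obstruction disappears asymptotically, and that for generic curves only the local intersection numbers remain.

Let $v$ be a rational point of $\sP$, regarded as a vertex. The initial degeneration $U_v=\init_v(U)$ is an arrangement complement over the residue field. Let $e$ be an edge leaving $v$, with primitive direction $\nu_e$. The order of a Laurent polynomial along $e$ is the least value of $\langle u,\nu_e\rangle$ on its monomials $\chi^u$. For a nonzero regular function $g$ on $U_v$, let $\ord_e(g)$ be the largest order of a Laurent polynomial that restricts to $g$. We call $\sP$ \textit{strongly balanced} if
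\begin{equation}\label{eq:strong}
\sum_{e\ni v}\omega(e)\ord_e(g)\leq 0
\end{equation}
for all $v$ and $g$. For monomials $g$, this is the usual balancing condition.

Fix $\epsilon>0$ and $\Omega\subset N_\RR$. An \textit{$(\epsilon,\Omega)$-approximation} of $\sP$ is an irreducible curve $C\subset U$, together with a positive rational number $m$, such that
\[
\Trop(C)\geq m\sP \ \text{ on } \Omega,\qquad \deg C\leq m(\deg \sP+\epsilon).
\]
For $\Omega=N_\RR$ this says that $\frac1m\Trop(C)$ is the sum of $\sP$ and an effective tropical cycle of degree at most $\epsilon$. Suppose that hypersurfaces $H_v\subset U_v$ are given for finitely many $v$. The approximation is \textit{generic} with respect to them if, for each such $v$, the components of the cycle $\init_v(C)$ that lie in $H_v$ have total degree at most $\epsilon m$.

\begin{mainthm}
For a tropical curve $\sP$ in $\Trop(U)$, the following are equivalent.
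\begin{enumerate}
\item The curve $\sP$ is strongly balanced.
\item For every $\epsilon>0$, every bounded $\Omega$, and every finite collection of hypersurfaces $H_v$, there is a generic $(\epsilon,\Omega)$-approximation of $\sP$.
\end{enumerate}
If $\sP$ has standard ends, one may take $\Omega=N_\RR$ in \textup{(2)}.
\end{mainthm}

For curves in general position there is nothing to check.

\begin{corollary}\label{cor}
Every tropical curve in $\Trop(U)$ that avoids the cells of codimension at least $2$ is strongly balanced, and hence has approximations as above.
\end{corollary}

In positive residue characteristic we can remove the error term. Call the cells of codimension $1$ \textit{walls}. We say that $\sP$ is \textit{simple} if it avoids the cells of codimension at least $2$ and if, whenever an edge $e$ leaves a point on a wall, $\nu_e$ remains primitive modulo the span of the wall.

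\begin{theorem}\label{thm:p}
Replace $K$ by the algebraic closure of a complete discretely valued field with residue field $\overline{\FF}_p$. Let $\sP$ be a simple tropical curve in $\Trop(U)$. For every bounded $\Omega$ there are an irreducible curve $C\subset U$ and a rational $m>0$ with $\Trop(C)=m\sP$ on $\Omega$. If $\sP$ has standard ends, one can achieve $\Trop(C)=m\sP$ everywhere.
\end{theorem}

\begin{remark}
The multiple, the error term, and the genericity are all needed. Example~\ref{ex} is a simple cubic of genus $1$ that has no realizable multiple over the Puiseux series, and that can require arbitrarily large multiples in positive residue characteristic. As for genericity, take the plane $x_0+x_1+x_2+x_3=0$. The tropicalization of the line $x_0+x_1=0$ is realizable by definition, but it violates \eqref{eq:strong} at the origin for $g=(x_0+x_1)^2/x_0x_2$.

We do not control the genus of $C$, and we do not treat ambient varieties other than linear spaces.
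\end{remark}

As in Nishinou--Siebert \cite{NS} and Ranganathan \cite{Ra}, we build a map from a nodal curve and then deform it. The difference is that we allow the obstruction group to be nonzero, and replace the curve by a cover at each order. Killing coherent cohomology by covers is a familiar technique in characteristic $p$ \cite{Bh,Br}. In characteristic $0$ it succeeds only at the cost of a few poles, which play a role like that of the teeth of a comb in \cite{GHS}. The components of the nodal curve come from the duality between pseudoeffective divisors and movable curves \cite{BDPP}, in the variational form of Lehmann--Xiao \cite{LX}. The formulation of the Main Theorem is modeled on Demailly's problem of approximating closed positive currents by algebraic cycles \cite{De}, see also \cite{BH}.

\subsection*{Terminology} We follow \cite{MS} for tropicalizations, initial degenerations, and stars. The cells of $\Trop(U)$ are those on whose interiors the matroid of $U_v$ is constant. The dimension of such a cell equals that of the stabilizer of $U_v$ in $T$. The cycle $m\sP$ is $\sP$ with its weights multiplied by $m$, and inequalities between cycles are inequalities of weights. We write $\be_0,\ldots,\be_r$ for the coordinate vectors in $N_\RR$. A tropical curve has \textit{standard ends} if each unbounded edge has one of these directions.

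\section{Degrees, models, and Artin fans}

In this section $K$ is the algebraic closure of any complete discretely valued field with algebraically closed residue field $k$, and its value group is $\QQ$. We write $R$ for the valuation ring of a finite extension over which the data at hand are defined, and $t$ for a uniformizer of $R$. We enlarge $R$ when necessary. Analytifications are taken over the completion of $K$.

\subsection{Degrees} Represent each lattice vector in $N_\RR$ by nonnegative integers, the least of which is $0$. The sum of $\omega(e)\nu_e$ over the unbounded edges of $\sP$ then has all of its entries equal, and their common value is $\deg\sP$. The degree of a curve in $T$ is the degree of its closure in $\PP^r$. It equals the degree of the tropicalization. Recall also that $\Trop(\init_vC)=\Star_v\Trop(C)$.

\begin{lemma}\label{lem:degree}
Every bounded set $\Omega$ lies in a bounded open set $\Omega^+$ with the following property. If $\sP'$ is a tropical curve with $\sP'\geq m\sP$ on $\Omega^+$, then for each $v\in\Omega$ the fan $\Star_v\sP'-m\Star_v\sP$ is effective of degree at most $\deg\sP'-m\deg\sP$.
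\end{lemma}

\begin{proof}
Consider the convex function $h(w)=w_0-v_0-\min_i(w_i-v_i)$ on $N_\RR$. For a tropical curve $\sQ$, let $\Delta_w(\sQ)$ be the weighted sum of the outgoing slopes of $h$ along $\sQ$ at $w$. Convexity and balancing give $\Delta_w(\sQ)\geq0$. Moreover $\Delta_v(\sQ)=\deg\Star_v\sQ$ and $\sum_w\Delta_w(\sQ)=\deg\sQ$.

Choose $\Omega^+$ to contain all $w$ with $\Delta_w(\sP)\neq0$, for all $v\in\Omega$. Every number $\Delta_w(\sP')-m\Delta_w(\sP)$ is then nonnegative, so the one with $w=v$ is at most their sum.
\end{proof}

\subsection{The model attached to $\sP$}\label{sec:model} Let $p_I$ be the Pl\"ucker coordinates of $X$. Subdivide $\sP$ so that on each edge $e$ a single index $i$ minimizes $w_i$, and a single set $I$ minimizes $\val(p_I)-\sum_{i\in I}w_i$, for all $w\in e$. The cone over $\sP$ defines a toric scheme $\sY$ over $R$, with a chart $\sY_e$ for each edge. By the first condition, $\sY$ maps to $\PP^r_R$. Let $\sX$ be the closure of $U$ in $\sY$, with charts $\sX_e$.

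For $j\notin I$, write $x_j=\sum_{i\in I}c_{ji}x_i$ on $X$. By Cramer's rule and the choice of $I$, we have $\val(c_{ji})+w_i\geq w_j$ on $e$. Since $e\subset\Trop(U)$, equality holds at an interior point for some $i=i(j)$, and hence it holds on all of $e$. The $r-n$ functions $x_j/(c_{j,i(j)}x_{i(j)})$ are therefore the coordinates of a torus factor of $\sY_e$. On $U$ they agree with regular functions on the complementary factor. Thus $\sX_e$ is a graph, and is identified with an open subscheme of
\begin{equation}\label{eq:charts}
\spec R[y,y']/(yy'-\tau_e)\times\GG_m^{n-1}\qquad\text{or}\qquad \spec R[y]\times \GG_m^{n-1},
\end{equation}
according as $e$ is bounded or not. Here $\val(\tau_e)$ is the lattice length $\ell(e)$.

The special fiber of $\sX$ has one smooth component
\[
X_v=U_v\cup\bigcup_{e\ni v}O_e
\]
for each vertex $v$, where $O_e$ is a divisor, open in $\GG_m^{n-1}$. The function $\ord_e$ of the introduction is the order of vanishing along $O_e$.

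Suppose that we insert a new vertex $u$ in the interior of $e$. Each term $c_{ji}x_i/(c_{j,i(j)}x_{i(j)})$ either has positive valuation at $u$ or is a monomial on $\GG_m^{n-1}$. It follows that $X_u=\PP^1\times O$ with $O$ open in $\GG_m^{n-1}$. The inequality \eqref{eq:strong} is then automatic at $u$, so strong balancing is a condition at finitely many points.

The \textit{Artin fan} is the quotient $\cA=[\sY/T]$ by the split torus over $R$. It has an open substack $\spec R$ for each vertex, which we call a \textit{vertex chart}. By \eqref{eq:charts}, the map $\sX\to\cA$ is smooth of relative dimension $n$. The divisor of $x_0$ is invariant, so the line bundle $\sO(1)$ descends from $\sY$ to $\cA$. We number the coordinates so that, on $X$, each $x_j$ is an $R$-linear combination of $x_0,\ldots,x_n$.

\subsection{Curves over the Artin fan}\label{sec:curves} A \textit{curve of type $m\sP$} is a proper flat formal $R$-scheme $\sC$, with connected nodal special fiber $C_0$ and disjoint marked sections in its smooth locus, together with the following data.
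\begin{itemize}
\item Each component of $C_0$ lies over a vertex of $\sP$, each node over a bounded edge, and each marking over an unbounded edge, compatibly with incidence.
\item Each node or marking $q$ has a contact order $\mu_q$, invertible in $k$. The contact orders over an edge $e$ add up to $m\omega(e)$.
\item Near a node over $e$ there are functions $a,b$, lifting coordinates on the two branches, with $ab\in R$ and $(ab)^{\mu_q}=\tau_e$. Near a marking, $a$ denotes an equation of the section.
\end{itemize}
The formulas $y=a^{\mu_q}$ and $y'=b^{\mu_q}$ define a map $\sC\to\cA$, which sends the complement of the nodes and markings to the vertex charts. This is a concrete form of the maps constructed in \cite{Ra}. By Grothendieck's existence theorem $\sC$ is algebraic, and its generic fiber $\sC_K$ is smooth and connected.

Let $\varpi\in R$ be a nonzero nonunit. A \textit{target} is a scheme $\sW$, smooth over $\cA\otimes R/\varpi$ and not necessarily separated, obtained from $\sX\otimes R/\varpi$ by gluing on open sets that lie over the vertex charts. A \textit{lift} is a map to $\sW$ over $\cA$. Near a node, this is a map to $\sX_e$ with $y=a^{\mu_q}h$ and $y'=b^{\mu_q}h^{-1}$ for a unit $h$.

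Suppose that we are given only a nodal curve $C_0$, with the first two items above, and a map $f_0\colon C_0\to\sW$ that has the prescribed contact orders with the $O_e$. Then there is a curve $\sC$ of type $m\sP$ for which $f_0$ is a lift. Indeed, scale the coordinates on the branches at each node so that $y$ and $y'$ have leading coefficient $1$. Then choose a deformation of $C_0$ with local equations $ab=\tau_e^{1/\mu_q}$.

Let $f_0\colon C_0\to\sW$ be a lift that is generically unramified on every component, and put $E=f_0^*T_{\sW/\cA}$. The \textit{normal bundle} $\cN$ is the quotient of $E$ by the subsheaf of sections that are tangent to the curve at its generic points. It is locally free of rank $n-1$. At a node this holds because the image of $a\partial_a-b\partial_b$ in the fiber of $E$ is $\mu_q(y\partial_y-y'\partial_{y'})\neq0$. We call $f_0$ \textit{free} if the restriction of $\cN$ to each component is generated by its global sections at the nodes and at the generic point. Freeness does not imply $H^1(C_0,\cN)=0$.

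\subsection{Positive intersection products} We use the following results of Boucksom--Favre--Jonsson and Ein--Lazarsfeld--Musta\c{t}\u{a}--Nakamaye--Popa.

\begin{theorem}[{\cite[Theorems A, B and Section 2]{BFJ}, \cite[Theorems B, C]{ELMNP}}]\label{thm:bfj}
Let $Y$ be a smooth complex projective variety of dimension $n\geq2$. The volume function is continuously differentiable on the big cone. Write $n\langle\xi^{n-1}\rangle\in N_1(Y)_\RR$ for its differential at $\xi$. Let $L$ be a big line bundle, let $\rho_j\colon Y_j\to Y$ resolve the base ideal of $|jL|$, and let $M_j$ be the free part. Then the class
\[
\langle L^{n-1}\rangle-j^{1-n}\rho_{j*}(M_j^{n-1})
\]
is pseudoeffective. If $F$ is a prime divisor with $\langle L^{n-1}\rangle\cdot F>0$ and $F_j$ is its strict transform, then $j^{1-n}M_j^{n-1}\cdot F_j$ tends to $\langle L^{n-1}\rangle\cdot F$ as $j\to\infty$ through sufficiently divisible integers.
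\end{theorem}

Taking $F$ very ample shows that the displayed class tends to $0$.

\section{Proof of the Main Theorem}

We begin with an outline. The obstructions to extending a lift $f_0$ over a fixed curve $\sC$ lie in $H^1(C_0,E)$. The varieties $U_v$ are often of logarithmic general type, so $E$ is often negative, and covers do not help. However, the map $\sC\to\cA$ survives when $\sC$ is deformed, and deforming $\sC$ absorbs the part of the obstruction that is tangent to the curve. What remains lies in $H^1(C_0,\cN)$. Strong balancing lets us make $f_0$ free, and then any such class dies on a cover once we allow poles on a small fraction of the sheets.

Each cover creates new cohomology, so this process cannot be run to infinite order. But a map to $X\cong\PP^n$ is given by sections of a line bundle subject to no equations, and sections that exist to finite order can be approximated by true sections on one more cover. An order depending only on $\sP$ and $\Omega$ suffices to determine the tropicalization.

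In Steps I--V we assume that $\sP$ is strongly balanced, and fix $\epsilon$, $\Omega$ and the $H_v$. Subdivide $\sP$ as in Section~\ref{sec:model}, so that the points carrying an $H_v$ are vertices. Enlarge $\Omega$ to contain all vertices.

\subsection{Step I: A curve at each vertex} For each vertex $v$, choose a smooth projective compactification $Y_v$ of $X_v$. Since $U_v$ is affine, its complement is a divisor, which we denote by $B_v$ and give the reduced structure.

\begin{lemma}\label{lem:local}
For every $\delta>0$ there are a positive integer $\lambda_v$ and a smooth irreducible projective curve $Z_v\to Y_v$, birational onto its image and not contained in $B_v$ or in the closure of $H_v$, with the following properties.
\begin{enumerate}
\item For each $e\ni v$ there are $\lambda_v\omega(e)$ distinguished points of $Z_v$ at which it meets $O_e$ transversally.
\item We have $Z_v\cdot B_v\leq\lambda_v\big(\sum_{e\ni v}\omega(e)+\delta\big)$.
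\item The normal sheaf of $Z_v$, modulo torsion, is generated by global sections at the distinguished points.
\end{enumerate}
\end{lemma}

\begin{proof}
We drop the subscript from $Y_v$ and $B_v$. The Picard group of $U_v$ is trivial, and its units are scalar multiples of monomials. So $\Pic(Y)$ is generated by the components of $B$, with the divisors of monomials as relations. Since $Y$ is rational, $\Pic(Y)_\RR=N^1(Y)_\RR$. By balancing, there is therefore a class $\alpha\in N_1(Y)_\RR$ that has degree $\omega(e)$ on the closure of $O_e$ and degree $0$ on all other components of $B$. Any other prime divisor $F$ is cut out in $U_v$ by a regular function $g$, and
\[
\alpha\cdot F=-\sum_{e\ni v}\omega(e)\ord_e(g)\geq0.
\]
Thus $\alpha$ is nonnegative on the pseudoeffective cone.

We now follow \cite{LX}. Let $\alpha'=\alpha+A^{n-1}$, with $A$ a small ample class. The pseudoeffective classes $\xi$ with $\alpha'\cdot\xi=1$ form a compact set, on which the volume attains its maximum at a big class. At that class, $\langle\xi^{n-1}\rangle$ is a positive multiple of $\alpha'$. Approximating $\xi$ by rational classes, we find a big line bundle $L$ and $\kappa>0$ such that $\kappa^{-1}\langle L^{n-1}\rangle$ is as close to $\alpha$ as we like.

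Let $Z_v\subset Y_j$ be the intersection of $n-1$ general members of the big and base point free system $|M_j|$. By Bertini's theorem it is smooth and irreducible, and it passes through a general point. It meets the strict transform of the closure of $O_e$ transversally, at points over $O_e$ where $\rho_j$ is an isomorphism.

Divide the number of these points, and the number $Z_v\cdot B$, by $\kappa j^{n-1}$. By Theorem~\ref{thm:bfj}, for $j$ large and divisible the quotients are as close as we like to $\omega(e)$ and to $\alpha\cdot B=\sum\omega(e)$. So (1) and (2) hold with $\lambda_v=\lfloor(1-\delta')\kappa j^{n-1}\rfloor$, where $\delta'>0$ is fixed beforehand and is small in terms of $\delta$.

The normal bundle of $Z_v$ in $Y_j$ is $M_j^{\oplus(n-1)}|_{Z_v}$, which is globally generated. It maps to the normal sheaf in $Y$, isomorphically wherever $\rho_j$ is an isomorphism. This gives (3).
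\end{proof}

\subsection{Step II: A free map to the special fiber} The curves $Z_v$ have two defects. They meet the boundary at a few unwanted points, and the curves at adjacent vertices do not meet $O_e$ at the same points. We enlarge the target to deal with the first defect, and insert rational bridges to deal with the second.

Insert a vertex $u$ at the midpoint of each bounded edge. Compactify $X_u=\PP^1\times O$ to $Y_u=\PP^1\times\PP^{n-1}$, and let $B_u$ be the complement of $U_u$. Choose $\varpi\in R$ such that
\begin{equation}\label{eq:precision}
\val(\varpi)>w_j-w_i\qquad\text{for all $i,j$ and all }w\in\sP\cap\Omega^+.
\end{equation}

For every vertex $v$, old or new, cover $Y_v$ by finitely many affine open sets $V$ on which $B_v$ has an equation $\beta$. Lift $V$ to a smooth affine scheme $\sV$ over $R/\varpi$, and lift $\beta$ to a function on $\sV$. Smooth liftings of a smooth affine variety are isomorphic, so we may identify $\sV[1/\beta]$ with the open subscheme of $\sX\otimes R/\varpi$ supported on $V\cap U_v$. Glue each $\sV$ along this open set to obtain a target $\sW$.

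The functions $\beta$ define a Cartier divisor $\partial$ on $\sW$, supported on the complement of $\sX$. For some integer $c>0$, the coordinates $x_0,\ldots,x_n$ extend to sections of
\[
\mathscr H=\sO(1)\otimes\sO(c\partial).
\]
The integer $c$ does not depend on the curves $Z_v$, and it remains valid after enlarging $R$.

Now choose $\delta$ so that $c\delta$ times the number of vertices is less than $\epsilon/3$. Apply Lemma~\ref{lem:local} at each old vertex, and let $m$ be a common multiple of the $\lambda_v$. Let $C_v\to Z_v$ be a cover of degree $m/\lambda_v$ that is totally ramified over the distinguished points. One is obtained by extracting a root of a function with simple zeros at those points.

Let $u$ be the midpoint of an edge $e$ joining $v$ and $v'$. On $C_u=\PP^1$ choose distinct points $q_i$ and $q'_i$, in bijection with the distinguished points of $Z_v$ and of $Z_{v'}$ that belong to $e$. By interpolation there is a map $\gamma_u\colon C_u\to\PP^{n-1}$, independent of $m$, that takes them to the corresponding points of $O$. The divisor
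\[
\frac m{\lambda_v}\sum q_i-\frac m{\lambda_{v'}}\sum q'_i
\]
has degree $m\omega(e)-m\omega(e)=0$, so it is the divisor of a rational function. This function and $\gamma_u$ define a map $C_u\to Y_u$.

Glue the curves $C_v$ and $C_u$ along the corresponding points, and mark the distinguished points that belong to unbounded edges. We obtain a connected nodal curve $C_0$. Near each remaining point that maps to one of the boundary divisors, send the curve to a chart $V$ containing the image of that point. This defines $f_0\colon C_0\to\sW$. By Section~\ref{sec:curves}, it is a lift for a curve of type $m\sP$.

The map $f_0$ is free. On $C_v$, the bundle $\cN$ is the pullback of the sheaf in Lemma~\ref{lem:local}(3), because $Z_v$ is transverse to the $O_e$ at the distinguished points. On $C_u$, it is a quotient of the globally generated bundle $E|_{C_u}=\sO\oplus\gamma_u^*T_{\PP^{n-1}}$.

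The pullback of $\sO(1)$ from $\cA$ to a curve of type $m\sP$ has degree $m\deg\sP$, as one sees from the divisor of $x_0$ on the generic fiber. The degree of $\partial$ is at most $m\delta$ on each $C_v$, and is independent of $m$ on each $C_u$. We fix $m$ so large that
\begin{equation}\label{eq:H}
\deg f_0^*\mathscr H\leq m(\deg\sP+\epsilon/3).
\end{equation}

\subsection{Step III: Lifting to finite order} This step is valid for any target and in any characteristic. Write $\varpi R=t^JR$.

Let $\sC$ be a curve of type $m\sP$, and let $D$ be a relative effective divisor on it that avoids the nodes and markings. If $s$ is a local equation for $D$, let $I$ be the ideal generated by $t/s$ in the sheaf of rings $\sO_\sC[t/s]$. Put
\[
\sC^D_j=\big(C_0,\ \sO_\sC[t/s]/I^{j+1}\big).
\]
Since $t,s$ is a regular sequence at the points of $D$, we have $\sC_0^D=C_0$ and $I^j/I^{j+1}=\sO_{C_0}(jD)$. Away from $D$, the scheme $\sC^D_j$ is the reduction of $\sC$ modulo $t^{j+1}$. It maps to $\sC$, and hence to $\cA$. If $D\leq D'$, there is a map $\sC_j^{D'}\to\sC_j^D$.

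Let $0<j<J$, and let $f\colon\sC^D_{j-1}\to\sW$ be a lift extending $f_0$. As $\sW$ is smooth over $\cA\otimes R/\varpi$, the extensions of $f$ to $\sC_j^D$ form a torsor under $E(jD)$. Denote by
\[
o(f)\in H^1(C_0,\cN(jD))
\]
the image of the class of this torsor.

\begin{lemma}\label{lem:reglue}
If $o(f)=0$, then $f$ extends to $\sC_j^D$ after $\sC$ is replaced by a curve of the same type with the same reduction modulo $t^j$.
\end{lemma}

\begin{proof}
Cover $C_0$ by two affine open sets $V_1,V_2$ whose intersection contains no node, no marking, no point of $D$, and no ramification point of $f_0$. On $V_1\cap V_2$, the kernel of $E\to\cN$ is the tangent bundle of $C_0$. By hypothesis, we can therefore choose extensions of $f$ over $V_1$ and $V_2$ that differ by $t^j\,df_0(\theta)$, for a vector field $\theta$ on $V_1\cap V_2$.

The part of $\sC$ over $V_1\cap V_2$ is smooth and affine, so it has an automorphism congruent to $\mathrm{id}+t^j\theta$ modulo $t^{j+1}$. Reglue the two pieces of $\sC$ by this automorphism or its inverse, so that the two extensions agree. The nodes, the markings and $D$ are unaffected. So is the map to $\cA$, because the overlap maps to the vertex charts.
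\end{proof}

Let $\Theta\subset C_0$ be a finite set that meets every component and contains the nodes, the markings and the support of $D$. By a \textit{cover} we mean a finite surjective map $\pi\colon C_0'\to C_0$ from a connected curve, such that $\pi$ is \'etale over a neighborhood of $\Theta$ and $C_0'$ is smooth away from the preimages of the nodes.

Every cover extends to a map $\sC'\to\sC$, where $\sC'$ has type $(m\deg\pi)\sP$. Over an affine neighborhood of $\Theta$ on which $\pi$ is \'etale, take the unique \'etale extension. Over $C_0\smallsetminus\Theta$, both curves are smooth and affine, so the source and the map can be extended. On the overlap both extensions are \'etale, so they are canonically isomorphic. The normal bundle of $f_0\pi$ is $\pi^*\cN$, and $f_0\pi$ is free if $f_0$ is.

\begin{lemma}\label{lem:kill}
Suppose that $f_0$ is free. For every $\eta\in H^1(C_0,\cN)$ and $\epsilon'>0$, there are a cover $\pi$ and an effective divisor $D'$ on $C_0'\smallsetminus\pi^{-1}(\Theta)$, with $\deg D'\leq\epsilon'\deg\pi$, such that $\pi^*\eta$ maps to zero in $H^1(C_0',\pi^*\cN(D'))$.
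\end{lemma}

\begin{proof}
On each component, choose $n-1$ sections of $\cN$ that form a basis at the nodes and at the generic point. The subsheaves they generate glue to a locally free subsheaf $F\subset\cN$ of finite colength, whose restriction to each component is trivial. Lift $\eta$ to $H^1(C_0,F)$, and let
\[
0\to F\to G\to\sO\to0
\]
be the corresponding extension. Let $\PP(G)$ be the bundle of lines in $G$. The divisor $\PP(F)$ has class $\zeta=c_1(\sO_{\PP(G)}(1))$. Since $G$ has degree $0$ on each component, $\zeta^n=0$.

On each component, $\operatorname{Sym}^dG^\vee$ is an iterated extension of trivial line bundles. Fix a line bundle $A$ on $C_0$ of sufficiently large degree on every component. Then, for every $d$ and every point $x$, the global sections of $\operatorname{Sym}^dG^\vee\otimes A$ surject onto the sum of its fibers over $\Theta\cup\{x\}$. Indeed, as $\Theta$ contains the nodes, the kernel of evaluation is a direct sum of sheaves on the components, and each is filtered by line bundles with no $H^1$.

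Let $Z\subset\PP(G)$ be the zero scheme of $n-1$ general sections of $\sO(d)\otimes A$. It has pure dimension $1$. Its fiber over each point of $\Theta$ consists of $d^{n-1}$ reduced points outside $\PP(F)$, so it is finite \'etale over a neighborhood of $\Theta$. Discard the components of $Z$ that lie in fibers, and normalize away from $\Theta$. This gives a finite map $\pi\colon C_0'\to C_0$ of degree $d^{n-1}$.

Let $D'$ be the pullback of $\PP(F)$. The discarded components have positive degree against $\zeta$, so
\[
\deg D'\leq(d\zeta+A)^{n-1}\cdot\zeta=(n-1)d^{n-2}\deg A.
\]
For large $d$ this is at most $\epsilon'\deg\pi$. The tautological line bundle gives a map $\sO(-D')\to\pi^*G$ that lifts the inclusion $\sO(-D')\to\sO$. Hence the extension class dies in $H^1(\pi^*F(D'))$. Finally, replace $C_0'$ by a connected component on which the ratio $\deg D'/\deg\pi$ is smallest.
\end{proof}

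\begin{proposition}\label{prop:lift}
Suppose that $f_0$ is free, and let $\epsilon'>0$. There is a composite of covers $\pi\colon C_0'\to C_0$, a curve $\sC'$ of type $(m\deg\pi)\sP$ with special fiber $C_0'$, and a divisor $D$ on $\sC'$ with $\deg D\leq\epsilon'\deg\pi$, such that $f_0\pi$ extends to a lift $(\sC')^D_{J-1}\to\sW$.
\end{proposition}

\begin{proof}
We start with $D=0$ and argue by induction on the order. Suppose that a lift $f$ is defined on $\sC^D_{j-1}$. The map $H^1(\cN)\to H^1(\cN(jD))$ is surjective, so we may choose a preimage $\eta$ of $o(f)$. Apply Lemma~\ref{lem:kill}, and extend the resulting cover and divisor $D'$ over $R$. Pull $f$ back to the thickening defined by $\pi^*D+D'$.

The obstruction is functorial, so the new obstruction is the image of $\pi^*\eta$ in
\[
H^1\big(\pi^*\cN(j\pi^*D+jD')\big).
\]
This image is zero, and Lemma~\ref{lem:reglue} extends the lift by one order. At each of the $J-1$ steps, the ratio of $\deg D$ to the total degree of the covers increases by an amount that we can make as small as we like.
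\end{proof}

\subsection{Step IV: Constructing the algebraic curve} Apply Proposition~\ref{prop:lift} to the map of Step II, with $\epsilon'=m\epsilon/3J$. Rename the resulting curve $\sC$, and write $m_1=m\deg\pi$, so that $\sC$ has type $m_1\sP$.

Trivialize $f^*\mathscr H$ near $D$, and use the trivialization to extend it from the complement of $D$ to a line bundle on $\sC\otimes R/\varpi$. The sections $f^*x_0,\ldots,f^*x_n$ then have poles bounded by $JD$. Twist by $JD$ and extend the result to a line bundle $\sL$ on $\sC$, which is possible because $H^2(C_0,\sO)=0$. We obtain sections $\sigma_0,\ldots,\sigma_n$ of $\sL/\varpi\sL$. They do not all vanish identically on any component, so $\sL$ has nonnegative degree on each component. By \eqref{eq:H},
\begin{equation}\label{eq:L}
\deg\sL\leq m_1(\deg\sP+2\epsilon/3).
\end{equation}

Let $\sigma$ be a section of $\sL/\varpi\sL$, and let $\widetilde\sigma$ denote any local extension of it to $\sL$. Let $C'\to\sC_K$ be a finite map of smooth irreducible curves, and let $z$ be a rational section of $\sL$ on $C'$. We write $z\equiv\sigma\pmod\varpi$ \textit{at} a point $q\in C_0$ if $|z-\widetilde\sigma|\leq|\varpi|$ at all points of $(C')^{\mathrm{an}}$ that reduce to $q$.

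\begin{lemma}\label{lem:alg}
For every $\epsilon'>0$ there are such $C'$ and $z$ for which the polar divisor of $z$ has degree at most $\epsilon'\deg(C'/\sC_K)$, and $z\equiv\sigma\pmod\varpi$ at the nodes, the markings and the generic points of $C_0$.
\end{lemma}

\begin{proof}
Regard $z$ as the fiber coordinate on $\sL$. Let $\mathscr F_d$ be the sheaf of polynomials of the form
\begin{equation}\label{eq:poly}
\sum_{j=0}^d\varpi^jb_j\,(z-\widetilde\sigma)^{d-j},\qquad b_j\in\sL^j.
\end{equation}
It does not depend on the choice of $\widetilde\sigma$. The filtration by degree in $z$ has graded pieces $\sO,\sL,\ldots,\sL^d$.

Fix a line bundle $A$ on $\sC$ of large degree on every component. Then $H^1(\sL^j\otimes A)=0$ for all $j\geq0$, and $A$ has a section $b_0$ that is a unit at the nodes, the markings and the generic points. For every $d$, there is therefore a global section $\Phi$ of $\mathscr F_d\otimes A$ with leading coefficient $b_0$.

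Choose $C'$ so that $\Phi$ splits over its function field. Where $b_0$ is a unit, $(z-\widetilde\sigma)/\varpi$ is integral for every root $z$, which gives the congruence. By Gauss's lemma, the sum of the polar divisors of the $d$ roots is at most the divisor of $b_0$. So some root has polar degree at most $\deg(C'/\sC_K)\deg(A)/d$, and we take $d$ large.
\end{proof}

Apply the lemma to each $\sigma_i$, and pass to a curve $C'$ that dominates all the resulting curves. We obtain rational sections $z_0,\ldots,z_n$. Define $z_{n+1},\ldots,z_r$ by the $R$-linear equations of $X$. Then $z_j\equiv f^*x_j\pmod\varpi$ for all $j$, at the nodes, the markings and the generic points. These sections define a map
\[
\varphi=[z_0:\cdots:z_r]\colon C'\to X.
\]
Put $M=m_1\deg(C'/\sC_K)$. If $\epsilon'$ is small, \eqref{eq:L} gives
\begin{equation}\label{eq:final}
\deg\varphi^*\sO(1)\leq M(\deg\sP+\epsilon).
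\end{equation}

\subsection{Step V: Computing the tropicalization} Let $q$ be a node of $C_0$ over an edge $e$. Let $S\subset\sC_K^{\mathrm{an}}$ be the open annulus of points that reduce to $q$, and let $S'$ be its preimage in $(C')^{\mathrm{an}}$. Choose the index $i$ that minimizes $w_i$ on $e$.

On $\sY_e$, each $x_j/x_i$ is a unit times a monomial in $y,y'$ with coefficient in $R$. Its valuation at $w\in e$ is $w_j-w_i$. This is less than $\val(\varpi)$, by \eqref{eq:precision} applied at the ends of the original edge. Up to units, $f^*y$ and $f^*y'$ are $a^{\mu_q}$ and $b^{\mu_q}$. The congruences therefore show that, on $S'$, the function $z_j/z_i$ has the same valuation as the corresponding monomial in $a^{\mu_q}$ and $b^{\mu_q}$.

Thus the tropicalization map on $S'$ factors through the retraction of $S$ onto its skeleton, which maps onto the interior of $e$ with expansion factor $\mu_q$. Tropical weights are sums of expansion factors \cite[Theorem 1.3]{BPR}. The expansion factors of $S'\to S$ above a general point of the skeleton add up to $\deg(C'/\sC_K)$. So $S'$ contributes $\mu_q\deg(C'/\sC_K)$ to the weight along $e$.

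The same argument applies to the residue disc of a marking, over the part of its edge that lies in $\Omega^+$. Summing over all $q$, we find
\begin{equation}\label{eq:contains}
\Trop(\varphi_*C')\geq M\sP\quad\text{on }\Omega^+.
\end{equation}
Let $C=\varphi(C')\cap U$. By \eqref{eq:final} and \eqref{eq:contains}, the curve $C$ and the number $M/\deg(C'/C)$ form an $(\epsilon,\Omega)$-approximation of $\sP$.

Suppose that a marking $q$ lies over an end $e$ with direction $\be_l$, and let $S'$ be the preimage of its residue disc. For $j\neq l$, the function $z_j/z_i$ has the expected constant valuation on all of $S'$. After scaling by a constant, $z_l/z_i$ differs from a unit times $a^{\mu_q}$ by a function whose absolute value is bounded by a constant less than $1$. So it maps $S'$ to the open unit disc, with absolute value $|a|^{\mu_q}$ near the boundary. It is therefore finite of degree $\mu_q\deg(C'/\sC_K)$, and $S'$ contributes this weight along the whole of $e$. Hence \eqref{eq:contains} holds on $N_\RR$ when $\sP$ has standard ends.

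It remains to check genericity at an old vertex $v$. Choose a model of $C'$ that dominates $\sC$, and on which the translate of $\varphi$ by a point of $T$ of valuation $-v$ extends to a map to $\PP^r_R$. Consider the components of its special fiber that dominate components of $C_0$ over $v$. By the congruences at the generic points, they map to $U_v$ through $f_0\pi$. Specialization of cycles commutes with proper pushforward, so
\[
\init_v(\varphi_*C')=\frac M{\lambda_v}\,Z_v^\circ+Z',
\]
where $Z_v^\circ$ is the image of $Z_v$ in $U_v$ and $Z'$ is effective. By Lemma~\ref{lem:degree}, the left side has degree at most $M(\deg\Star_v\sP+\epsilon)$. By Lemma~\ref{lem:local}(1), we have $\deg Z_v^\circ\geq\lambda_v\deg\Star_v\sP$. Thus $\deg Z'\leq\epsilon M$. Since $Z_v^\circ$ is not contained in $H_v$, the approximation is generic. This proves that (1) implies (2), together with the assertion about standard ends.

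\subsection{Step VI: The converse} Assume (2). Fix a rational point $v\in\sP$ and a nonzero regular function $g$ on $U_v$. Let $H_v$ be the zero locus of $g$. Let $(C,m)$ be a generic $(\epsilon,\{v\}^+)$-approximation, and let $Z$ be the part of the cycle $\init_v(C)$ that is not contained in $H_v$. By Lemma~\ref{lem:degree} and genericity,
\[
\Trop(Z)=m\Star_v\sP+\sQ'-\sQ'',
\]
where $\sQ'$ and $\sQ''$ are effective fans of degree at most $\epsilon m$.

Each puncture $q$ of the normalization of $Z$ has a direction $\nu_q$, which records the orders of the monomials at $q$. If $\nu_q=l\nu_e$ with $l>0$, then $\ord_q(g)\geq l\ord_e(g)$ by the definition of $\ord_e$. In all cases $\ord_q(g)\geq-c\|\nu_q\|$. Here $\|\nu\|$ is the sum of the entries of the normalized representative of $\nu$, and $c$ depends only on $g$. Enlarge $c$ so that also $|\ord_e(g)|\leq c\|\nu_e\|$ for all $e\ni v$.

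For an effective fan of degree $d$, the weighted sum of $\|\nu\|$ over its rays is $(r+1)d$. Since $g$ is regular on $Z$, the sum of $\ord_q(g)$ over the punctures, counted with the multiplicities of $Z$, is at most $0$. Hence
\[
m\sum_{e\ni v}\omega(e)\ord_e(g)\leq2c(r+1)\epsilon m.
\]
Dividing by $m$ and letting $\epsilon\to0$ gives \eqref{eq:strong}. This completes the proof of the Main Theorem. \qed

\subsection{Curves that avoid codimension two}\label{sec:walls} We now prove Corollary~\ref{cor}. If $v$ lies outside the cells of codimension at least $2$, then $U_v\cong\Lambda\times\GG_m^{n-1}$. Here $\Lambda$ is $\PP^1$ with at least two punctures, and the second factor is a subtorus of $T$.

The divisors $O_e$ are invariant under this subtorus. So $\ord_e(\sum g_u\chi^u)$ is the least of the numbers $\ord_e(g_u\chi^u)$, where the $g_u$ are functions on $\Lambda$. Monomials contribute nothing to \eqref{eq:strong}, by balancing. It therefore suffices to treat a regular function $g$ on $\Lambda$.

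The restriction of $\ord_e$ to the function field of $\Lambda$ is $a_e\ord_{p(e)}$, for a puncture $p(e)$ and an integer $a_e\geq0$. Balancing, applied to the units of $\Lambda$, shows that
\[
d_v=\sum_{p(e)=p}\omega(e)a_e
\]
does not depend on the puncture $p$. The left side of \eqref{eq:strong} is then $d_v\sum_p\ord_p(g)\leq0$. \qed

\section{Positive residue characteristic}

In Sections~\ref{sec:p1}--\ref{sec:p3} we prove Theorem~\ref{thm:p}, so $k=\overline{\FF}_p$ and $\sP$ is simple. The error in the Main Theorem came from three places: Step II, Lemma~\ref{lem:kill} and Lemma~\ref{lem:alg}. We give an exact replacement for each. The target is $\sX\otimes R/\varpi$ itself. The first two replacements use a matching argument like the one in Leighton's theorem on common covers of graphs \cite{Le}.

\subsection{The special fiber}\label{sec:p1} Subdivide $\sP$ as in Section~\ref{sec:model}, and let $T_v$ be the stabilizer of $U_v$. We claim that there is a map $\PP^1\to X_v$ that meets each $O_e$ transversally at exactly $\omega(e)$ points.

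If $v$ is interior to a maximal cell, then $U_v\cong T_v$. Choose $\omega(e)$ distinct points of $\PP^1$ for each $e$. By balancing, there is a rational map to $T_v$ that has order $\nu_e$ at these points and is regular elsewhere.

If $v$ is on a wall, then simplicity says that $a_e=1$ for all $e$, in the notation of Section~\ref{sec:walls}. Choose a map of degree $d_v$ from $\PP^1$ to the compactification of $\Lambda$ that is \'etale over the punctures. Assign $\omega(e)$ of the points over $p(e)$ to each edge $e$. Then choose the map to $T_v=\GG_m^{n-1}$ as before. This proves the claim.

In both cases $O_e$ is a torsor under a quotient of $T_v$ by a subtorus. At a point of the curve lying on $O_e$, the fiber of the normal bundle is the tangent space of $O_e$. It is therefore generated by the vector fields coming from $T_v$.

Choose a finite field $\FF$ over which all these curves and points are defined and the tori are split. For each $v$, take all translates of the chosen map by $T_v(\FF)$, and repeat each of them $|\FF^\times|$ times if $v$ is on a wall. There are now $|\FF^\times|^n$ curves over each vertex. For a bounded edge $e$, each point of $O_e(\FF)$ is hit exactly $|\FF^\times|\omega(e)$ times from either side. Match the preimages, glue them to form nodes, and take a connected component $C_0$ of the result.

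Counting nodes shows that adjacent vertices carry the same number of components of $C_0$. Thus we have a free lift $f_0\colon C_0\to\sX$ for a curve of type $m\sP$. All components are rational, and all contact orders are $1$.

\subsection{Lifting without poles}

\begin{lemma}\label{lem:killp}
Let $f_0$ be free, and suppose that all components of $C_0$ are rational. Then every $\eta\in H^1(C_0,\cN)$ dies on a connected finite \'etale cover of $C_0$.
\end{lemma}

\begin{proof}
On each component $\Gamma$, the bundle $\cN$ is a sum of line bundles of nonnegative degree. Hence the torsor with class $\eta$ has sections over $\Gamma$, and they take every value at each node.

Work over a finite field of definition. Let $S_\Gamma$ be the finite set of these sections, and let $S_q$ be the fiber of the torsor at a node $q$. Each evaluation map $S_\Gamma\to S_q$ is a surjective map of affine spaces, so its fibers have equal size. Let $l$ be a common multiple of the numbers $|S_\Gamma|$, and take $l/|S_\Gamma|$ copies of $\Gamma$ for each element of $S_\Gamma$.

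At a node $q$, each value now occurs on $l/|S_q|$ copies of either branch. Glue copies with equal values in pairs. The result is a finite \'etale cover on which the torsor has a section, and we take a connected component.
\end{proof}

Use this lemma in place of Lemma~\ref{lem:kill} in the proof of Proposition~\ref{prop:lift}. For any $\varpi$, we obtain a curve $\sC$ of type $m_1\sP$ and a lift $f\colon\sC\otimes R/\varpi\to\sX$. Every component of its special fiber is a translate of one of the curves of Section~\ref{sec:p1}.

\subsection{Algebraization without poles}\label{sec:p3} Let $\sL$ be the pullback of $\sO(1)$ from $\cA$. Its degree $\delta_v$ on a component over $v$ depends only on $v$, and $\sum\delta_v=\deg\sP>0$. Since $\sP$ is connected, there is a function $\psi$ from its vertices to $\QQ_{\geq0}$ with
\[
\delta_v+\sum_{e=vv'}\omega(e)\,\frac{\psi(v')-\psi(v)}{\ell(e)}>0\qquad\text{for all }v.
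\]
The function $\psi$ does not depend on $\varpi$. We may therefore take $\varpi=\varpi_0\varpi_1$, where $\varpi_0$ satisfies \eqref{eq:precision} and $\val(\varpi_1)\geq\max\psi$. As before, $\Omega$ is assumed to contain the vertices.

Let $\Psi$ be the vertical $\QQ$-divisor on $\sC$ that has coefficient $\psi(v)/\val(t)$ on each component over $v$. The displayed inequalities say that $\sL(\Psi)$ is ample, and we have $0\leq\Psi\leq\operatorname{div}(\varpi_1)$.

The next argument resembles the patching of polynomials in the Fekete--Szeg\H{o} theorem \cite{Ru}.

\begin{lemma}\label{lem:algp}
For every section $\sigma$ of $\sL/\varpi\sL$, there are a finite map $C'\to\sC_K$ and a regular section $z$ of $\sL$ on $C'$ with $z\equiv\sigma\pmod{\varpi_0}$ at every point of $C_0$.
\end{lemma}

\begin{proof}
Choose $l>0$ such that $l\Psi$ is Cartier, and put $\mathscr M_j=\varpi^j\sL^j(\lfloor j/l\rfloor l\Psi)$. Then
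\[
\varpi\sL\cdot\mathscr M_j\subset\mathscr M_{j+1},\qquad \varpi^j\sL^j\subset\mathscr M_j\subset\varpi_0^j\sL^j.
\]
By the first inclusion, the sheaf $\mathscr G_d$ of polynomials $\sum_{j=0}^d b_j(z-\widetilde\sigma)^{d-j}$ with $b_j\in\mathscr M_j$ does not depend on $\widetilde\sigma$. By Serre vanishing there is $j_0\geq1$ with $H^1(\mathscr M_j)=0$ for $j\geq j_0$. So the subsheaf $\mathscr G_d'\subset\mathscr G_d$ of polynomials of degree at most $d-j_0$ has no $H^1$.

Let $d>j_0$ be a power of $p$, so large that $\binom dj\in\varpi^jR$ for $0<j<j_0$. For each local extension $\widetilde\sigma$, the polynomial
\[
\sum_{j<j_0}\binom dj\widetilde\sigma^{\,j}(z-\widetilde\sigma)^{d-j}
\]
lies in $\mathscr G_d$. By the binomial theorem, it differs from $z^d$ by terms of degree at most $d-j_0$. The differences of these local polynomials thus form a cocycle in $\mathscr G'_d$, and this cocycle is a coboundary. Hence $\mathscr G_d$ has a monic global section. Any root $z$ of it is regular, and $(z-\widetilde\sigma)/\varpi_0$ is integral because $\mathscr M_j\subset\varpi_0^j\sL^j$.
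\end{proof}

As in Step IV, we obtain a map $\varphi\colon C'\to X$, this time with $\deg\varphi^*\sO(1)\leq M\deg\sP$. The computation in Step V gives $\Trop(\varphi_*C')\geq M\sP$ on $\Omega^+$, and on $N_\RR$ if the ends are standard. An effective tropical cycle of degree $0$ is zero. So Lemma~\ref{lem:degree} gives equality on $\Omega$, and equality holds everywhere if the ends are standard. This proves Theorem~\ref{thm:p}. \qed

\subsection{The necessity of multiples and errors}

\begin{example}\label{ex}
Let $K$ be as in the Main Theorem or as in Theorem~\ref{thm:p}, and let $\mu\in R^\times$. Define a plane $X\subset\PP^5$ by
\[
x_3=x_1-\mu x_2+c_0x_0,\qquad x_4=x_2-x_0+c_1x_1,\qquad x_5=x_0-x_1+c_2x_2,
\]
where the $c_i\in R$ have general residues. No three of the six lines are concurrent over the residue field. So $\Trop(U)$ is the union of the cones spanned by pairs $\be_i,\be_j$.

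Start with the triangle whose vertices are $\be_0,\be_1,\be_2$. At the vertex $\be_i$, attach ends with directions $\be_j$, for the two indices $j\in\{3,4,5\}$ other than $i+3$. Also attach an edge from $\be_i$ to $4\be_i+\be_{i+3}$. At its far end, attach an end with direction $\be_{i+3}$, and an end of weight $3$ with direction $\be_i$. All other weights are $1$. The result is a simple tropical curve $\sP$ of degree $3$ and genus $1$, with standard ends.

Suppose that $\Trop(C)=m\sP$, and let $F(x_0,x_1,x_2)$ be the equation of $C$, which has degree $3m$. The ends of weight $3$ determine the reductions of the points at which the closure of $C$ meets the coordinate triangle. The ratio $x_1/x_2$ reduces to $\overline\mu$ at each of its points on $x_0=0$. The ratios $x_2/x_0$ on $x_1=0$, and $x_0/x_1$ on $x_2=0$, reduce to $1$. The product of all $9m$ ratios is
\[
\pm\frac{F(0,0,1)}{F(0,1,0)}\cdot\frac{F(1,0,0)}{F(0,0,1)}\cdot\frac{F(0,1,0)}{F(1,0,0)}=\pm1.
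\]
Hence $\overline\mu^{\,3m}=\pm1$.

Over the Puiseux series with $\mu=2$, no multiple of $\sP$ is realizable, although Corollary~\ref{cor} approximates $\sP$ with arbitrarily small error. When $k=\overline{\FF}_p$, some multiple is realizable by Theorem~\ref{thm:p}, but $6m$ must be divisible by the order of $\overline\mu$.
\end{example}

\end{document}
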